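\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sm}{\wedge}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ho}{\mathrm{h}}
\newcommand{\Hom}{\mathrm{Hom}}
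\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\piA}{\pi^{\mathcal{A}}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Equivariant stable homotopy at large primes: algebraic models for all compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$, every chromatic height $n$ and all sufficiently large primes $p$, we construct an abelian category of finite injective dimension whose derived category is triangulated equivalent to the homotopy category of $E(n)$-local genuine $G$-spectra with $p$-adic coefficients. The equivalence extends to homotopy $k$-categories, in a range growing linearly with $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Background}

The programme behind \cite{G3} asks for a description of equivariant cohomology theories by differential objects in an abelian category assembled from data at the closed subgroups. It has been pursued rationally, that is, at chromatic height zero. We show that such a description exists at every height and for every compact Lie group, once the prime is large.

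\subsection{History}
Greenlees conjectured that rational $G$-spectra are modelled by an abelian category whose injective dimension is the rank of $G$. For tori this is a theorem of Greenlees and Shipley \cite{GS}, and the forms of the model used there are reconciled in \cite{G3}. Later work treats the toral part for any group \cite{BGK} and groups of small rank (see \cite{GSp2}).

Without a group action, one can go to positive height. Bousfield \cite{Bous} gave an algebraic classification of $K$-local spectra at odd primes, and Franke \cite{Franke} proposed an algebraic model for $E(n)$-local spectra at large primes. An asymptotic version is due to Barthel, Schlank and Stapleton \cite{BSS}, and the model was established by Pstr\k{a}gowski \cite{P} and Patchkoria and Pstr\k{a}gowski \cite{PP}.

\subsection{Beyond height zero}
Let $\bS$ be the $p$-complete sphere, and let $\cS(G)$ be the $\infty$-category of $\bS$-modules in genuine $G$-spectra. We write $\cS_n(G)$ for the full subcategory of objects all of whose fixed point spectra are $E(n)$-local. The homotopy $k$-category $\ho_k\cC$ retains the homotopy groups of mapping spaces in degrees less than $k$, so that $\ho_1\cC=\ho\cC$ is the homotopy category.

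\begin{thm}\label{main}
Let $G$ be a compact Lie group of rank $r$. There is an integer $N$, depending only on $G$, with the following property. Let $n,k\geq1$, put
$$d=(\dim G+n+1)(r+n^2+n+1),$$
and let $p>N(d+k+1)$ be prime. Then there is an abelian category $\cA_n(G)$ with a shift, having enough injectives and injective dimension at most $d$, and an equivalence
$$\ho_k\cS_n(G)\simeq\ho_kD(\cA_n(G))$$
with the derived category of differential objects in $\cA_n(G)$. It takes a conservative homology functor $\piA:\cS_n(G)\lra\cA_n(G)$ to homology. If $k\geq3$, the equivalence of homotopy categories is triangulated.
\end{thm}

The same follows for $p$-complete $E(n)$-local $G$-spectra, for $K(n)$-local $G$-spectra, and for any prescription of heights at the various subgroups (Corollary \ref{support}).

There are limits to what we prove. The rational layer of $\cS_n(G)$ has coefficients in $\Q_p$ and not in $\Q$. The bound $d$ is not meant to be sharp, and no monoidal statement is made. Finally, $\cA_n(G)$ is an analogue of the torsion model (see \cite{BGPW}); we do not give it a presentation as small as those of \cite{G3}.

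\subsection{Weights in place of sparseness}
The non-equivariant theorem depends on $E(n)_*$ being concentrated in degrees divisible by $2p-2$. This sparseness is lost for groups of positive dimension, because Euler classes have degree $2$.

Our substitute is a Galois symmetry of $\cS(G)$ which multiplies Euler classes by a root of unity. We show that a single symmetry can be chosen which fixes all closed subgroups up to conjugacy, and which acts on maps of degree $j$ between suitable injective objects by $v^j$, for a root of unity $v$ of large order.

The use of Galois symmetry in homotopy theory is due to Sullivan \cite{Sul}. The principle that weights force formality goes back to Deligne and Sullivan, and its version in a range with torsion coefficients is due to Cirici and Horel \cite{CH}. The passage from injectives to the whole category follows the strategy of \cite{P,PP}; we prove the form we need.

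\subsection{The plan}
Section \ref{sec:inj} gives an abstract criterion for algebraicity. Sections \ref{sec:sub} and \ref{sec:gal} supply the group theory and the symmetry. We construct $\cA_n(G)$ in Section \ref{sec:model}, calculate weights in Section \ref{sec:pure}, and assemble the results in Section \ref{sec:app}. Subgroups are closed, $H^e$ is the identity component of $H$, and $\map$ denotes a mapping spectrum. Functor categories are formed in a larger universe when necessary.

\section{Injective classes}\label{sec:inj}

\subsection{The associated abelian category}

\begin{defn}
Let $\cI$ be a full subcategory of a stable $\infty$-category $\cC$, closed under shifts, finite sums and retracts. A map $X\lra X'$ is {\em monic} if $[X',J]\lra[X,J]$ is onto for all $J\in\cI$. We call $\cI$ an {\em injective class} if every object has a monic map to an object of $\cI$, and only zero objects have no non-zero maps to $\cI$.

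The objects of $\cI$ have {\em dimension} $0$. An object $X$ has dimension $\leq e$ if there is a cofibre sequence $X\lra I\lra X'$ with the first map monic, $I\in\cI$, and $X'$ of dimension $\leq e-1$.
\end{defn}

Suppose $\cC$ is presentable. Then idempotents split in $\ho\cI$, and $\ho\cI$ has weak cokernels. By Freyd's construction \cite{Freyd}, the opposite $\cA$ of the category of finitely presented additive functors $\ho\cI\lra\mathrm{Ab}$ is abelian with enough injectives, and its category of injectives is $\ho\cI$. Suspension gives it a shift $[1]$.

The functor $\piA(X)=[X,-]$ is homological and conservative, and
$$[X,I]=\Hom_{\cA}(\piA X,\piA I)\qquad\text{for }I\in\cI .$$
In particular $X\in\cI$ if $\piA X$ is injective. The dimension of $X$ is therefore the injective dimension of $\piA X$.

When $\cA$ has finite injective dimension, $D(\cA)$ denotes the $\infty$-category of objects $M$ with a differential $M\lra M[1]$, localized at the quasi-isomorphisms. We use the standard facts \cite{Franke,PP} that it is stable, and that $[M,I]=\Hom(H_*M,I)$ if $I$ is injective with zero differential. These $I$ form an injective class.

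\subsection{Truncation}

\begin{prop}\label{trunc}
Let $\cI\subseteq\cC$ and $\cI'\subseteq\cC'$ be injective classes for which all objects have dimension $\leq d$. If $l>d$, an equivalence $\ho_l\cI\simeq\ho_l\cI'$ induces an equivalence $\ho_{l-d}\cC\simeq\ho_{l-d}\cC'$, compatible with the functors $[X,-]$ on injectives.
\end{prop}

\begin{proof}
We work with additive functors from $\cI$ to spectra, and put $\nu X=\tau_{\geq0}\map(X,-)$. A cofibre sequence $Y\lra I\lra Y'$ with monic first map gives a cofibre sequence $\nu Y'\lra\nu I\lra\nu Y$. The Yoneda lemma and induction on dimension now give two facts:
\begin{itemize}
\item $\map(X,Y)\simeq\map(\nu Y,\map(X,-))$;
\item $\map(\nu Y,M)$ is $(l-d)$-connective whenever $M$ is $l$-connective.
\end{itemize}
Since $\nu Y$ is connective, the first shows that $\Map(X,Y)\simeq\Map(\nu Y,\nu X)$. The second then shows that
$$\Map(X,Y)\lra\Map(\tau_{<l}\nu Y,\tau_{<l}\nu X)$$
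is an isomorphism on $\pi_i$ for $i<l-d$.

Additive functors with homotopy in degrees $[0,l)$ factor uniquely through $\ho_l\cI$. Thus $\ho_{l-d}\cC$ and $\ho_{l-d}\cC'$ embed contravariantly in the same category, and it remains to compare the images.

Objects of $\cI$ have partners in $\cI'$. Given $Y\lra I\lra Y'$ as above, we may suppose by induction that $I\lra Y'$ corresponds to a map in $\cC'$. Let $Z$ be the fibre of that map. The map out of $Z$ is monic, since this amounts to the injectivity of $\pi_0\nu Y'\lra\pi_0\nu I$. Hence both $\tau_{<l}\nu Y$ and $\tau_{<l}\nu Z$ are the truncated cofibre of $\tau_{<l}\nu Y'\lra\tau_{<l}\nu I$. By symmetry the images agree.
\end{proof}

\begin{prop}\label{rigid}
Let $\cJ$ be an additive $\infty$-category with an autoequivalence $[1]$, whose mapping spaces have $\pi_i=0$ for $0<i<l$. Let $U:\cJ\lra\cI$ be a functor with $U\circ[1]\simeq\Sigma\circ U$, inducing an equivalence $\ho\cJ\simeq\ho\cI$. Then $\ho_l\cI$, with this identification of its homotopy category, depends only on $(\cJ,[1])$.
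\end{prop}

\begin{proof}
Let $\cM$ be the category of additive functors from $\cJ^{op}$ to spectra, and let $yJ$ be the connective representable functor. Put $(sM)(J)=\Sigma M(J[1])$. In the category of pairs $(M,\,sM\to M)$, the free object on $M$ is $\bigoplus_{j\geq0}s^jM$. Let $\cK$ be the full subcategory of free objects on the $yJ$; it depends only on $(\cJ,[1])$.

For $Y\in\cC$, the functor $RY=\map(U-,Y)$ has a natural equivalence $sRY\simeq RY$. The space of maps to this pair from the free object on $yJ$ is $\Map(UJ,Y)$. Thus $R$ has a left adjoint on $\cK$, which is an essentially surjective functor $\cK\lra\cI$. On $\pi_i$ of mapping spaces it gives
$$\bigoplus_{j=0}^{i}\pi_{i-j}\Map_{\cJ}(J[j],J')\lra[\Sigma^iUJ,UJ'],$$
and it is induced by $U$ on each summand. For $i<l$ only the summand $j=i$ is non-zero, and the map is an isomorphism. Hence $\ho_l\cK\simeq\ho_l\cI$.
\end{proof}

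\subsection{A criterion}
If $\sigma$ is an autoequivalence, a {\em $\sigma$-object} is an object $X$ with an equivalence $\sigma X\simeq X$. There is an action of $\sigma$ on maps between $\sigma$-objects. Mapping spectra in the category $\cC^{h\Z}$ of $\sigma$-objects are the fibres of $\sigma-1$.

\begin{thm}\label{criterion}
Let $\cC$ be presentable, stable and $\bS$-linear, with an injective class $\cI$ whose abelian category $\cA$ has injective dimension $\leq d$. Let $\sigma$ be an $\bS$-linear autoequivalence, and let $v\in\mu_{p-1}\subset\Z_p^\times$ have order $m$. Suppose there is a class $\cI_0$ of $\sigma$-objects lying in $\cI$ such that

(i) every object of $\cI$ is a retract of a finite sum of shifts of members of $\cI_0$;

(ii) for $I,I'\in\cI_0$ and all $j$, $\sigma$ acts on $[\Sigma^jI,I']$ as $v^j$.

\noindent Then $\ho_k\cC\simeq\ho_kD(\cA)$, compatibly with homology, for $1\leq k\leq m-1-d$.
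\end{thm}

\begin{proof}
Define an autoequivalence $[1]$ of $\cC^{h\Z}$ by suspending and multiplying the structure map by $v^{\pm1}$. The sign is chosen so that $\sigma$ acts on $\pi_j\map(I[a],I'[b])$ as $v^j$ for all $a,b$. Let $\cJ\subseteq\cC^{h\Z}$ consist of the retracts of finite sums of the objects $I[a]$ with $I\in\cI_0$.

Since $v^j-1$ is a unit for $0<j<m$, the long exact sequence for $\sigma-1$ shows two things: the forgetful functor $\ho\cJ\lra\ho\cI$ is fully faithful, and mapping spaces in $\cJ$ have $\pi_j=0$ for $0<j<m-1$. The forgetful functor is essentially surjective by (i), since idempotents split in $\ho(\cC^{h\Z})$.

Proposition \ref{rigid}, with $l=m-1$, therefore applies to the forgetful functor. It also applies to
$$\cJ\lra\ho\cJ\simeq\mathrm{Inj}(\cA)\lra D(\cA).$$
The two injective classes thus have the same homotopy $l$-category, and we apply Proposition \ref{trunc}.
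\end{proof}

\section{Closed subgroups}\label{sec:sub}

We need bounds which are uniform over all subgroups. The first two lemmas belong to the circle of ideas of tom Dieck's finiteness theorem \cite{tD}; see also \cite{Gspec}.

\subsection{Finiteness}

\begin{lemma}\label{list}
There is a finite list of subgroups $H$ of $G$ such that every subgroup is conjugate to one satisfying
$$[H^e,H^e]\subseteq K\subseteq H\qquad\text{and}\qquad KH^e=H$$
for some $H$ in the list.
\end{lemma}

\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups $D=[K^e,K^e]$. Passing to $N_G(D)/D$, we may suppose $K^e$ is a torus. Then $K$ is the closure of an increasing union of finite groups. By Jordan's theorem it has an abelian normal subgroup $A$ of bounded index.

If $G\subseteq U(s)$ then $A$ is topologically generated by $s$ elements. Its centralizer is therefore an isotropy group of the compact $G$-manifold $G^s$, and lies in one of finitely many conjugacy classes. The centre $C$ of this centralizer contains $A$ and is normalized by $K$.

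Put $T=C^e$. Then $KT/T$ is a subgroup of bounded order in $N_G(T)/T$. There are finitely many conjugacy classes of such subgroups, and we take $H=KT$.
\end{proof}

\begin{lemma}\label{components}
The number of components of $(G/K)^L$ is bounded independently of $K$ and $L$.
\end{lemma}

\begin{proof}
Take $H$ for $K$ as in Lemma \ref{list}. Embed $G/H$ as an orbit in a real representation $V$, where it is a real algebraic set. Its linear sections $(G/H)\cap V^L$ have boundedly many components by Milnor's bound \cite{Milnor}.

The fibre $H/K$ of $G/K\lra G/H$ is a torus $\bar T$ of dimension $\leq r$. The group $H$ acts on it by affine maps, with linear parts factoring through $\pi_0H$. Each non-empty fibre of $(G/K)^L\lra(G/H)^L$ is therefore a coset of $\bar T^Q$ for some $Q\subseteq\pi_0H$. The group $\pi_0(\bar T^Q)=H^1(Q;\pi_1\bar T)$ has bounded order.

Finally, the components of both fixed sets are orbits of $N_G(L)^e$. Each component upstairs therefore maps onto a component downstairs, and the bound follows.
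\end{proof}

\subsection{Fields of definition}
Bold letters denote complexifications. Conjugacy classes of subgroups of $G$ correspond to conjugacy classes of reductive subgroups of $\bG$, and $G/H\lra\bG/\bH$ is a $G$-homotopy equivalence. We use this to pass freely between compact and reductive groups. By the rigidity of reductive groups, $\bG$ is defined over $\overline{\Q}$, and each reductive subgroup has a conjugate defined over $\overline{\Q}$.

\begin{lemma}\label{field}
There is a single number field $k_0$ over which $\bG$ and some conjugate of each of its reductive subgroups are defined.
\end{lemma}

\begin{proof}
Arrange that the groups in Lemma \ref{list} are defined over $\overline{\Q}$. For each, write
$$\bH/[\bH^e,\bH^e]=\mathbf T\cdot Q$$
with $\mathbf T$ a torus and $Q$ a finite subgroup. Choose $k_0$ so that all these groups are defined over $k_0$, the tori are split, and the points of $Q$ and the $|Q|$th roots of unity are rational.

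Let $\mathbf K$ be as in Lemma \ref{list}, and factor out $[\bH^e,\bH^e]$. The group $\mathbf B=\mathbf K\cap\mathbf T$ is defined over $k_0$, as is every subgroup of a split torus. Now $\mathbf K/\mathbf B$ is a complement to the split torus $\bar{\mathbf T}=\mathbf T/\mathbf B$. It therefore has the form $\{c(q)q\mid q\in Q\}$ for a cocycle $c:Q\lra\bar{\mathbf T}$.

Since $|Q|$ kills $H^1(Q;\bar{\mathbf T})$ and $\bar{\mathbf T}$ is divisible, we may conjugate by an element of $\mathbf T$ so that $c$ takes values in the $|Q|$-torsion. All points of $\mathbf K/\mathbf B$ are then rational over $k_0$.
\end{proof}

We fix such a representative $K$ of each conjugacy class, and write $W_K=N_G(K)/K$. We also fix a maximal torus $T_K$ of $W_K$ defined over $k_0$, with preimage $S_K\subseteq N_G(K)$.

\begin{prop}\label{sigma}
There is an integer $N$ such that the following hold for all primes $p>N$.

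(i) No Euler characteristic $\chi(W_K/T_K)$ is divisible by $p$.

(ii) There is an automorphism $\sigma$ of $\C$ over $k_0$ acting on $H^2(\bP^1;\Z_p)$ as $v^{-2}$, where $v\in\mu_{p-1}$ has order at least $(p-1)/N$. Every $\mathbf T_K$ is split over the fixed field of $\sigma$. For all $K,L$ and all $A\subseteq T_L$, $\sigma$ fixes each component of $((\bG/\mathbf S_K)^{\mathbf L})^{\mathbf A}$.
\end{prop}

\begin{proof}
The number $\chi(W_K/T_K)$ is $|\pi_0W_K|$ times the order of the Weyl group of $W_K^e$. It is bounded by Lemma \ref{components}, since $W_K=(G/K)^K$.

Let $c$ bound the orders of finite subgroups of $GL_r(\Z)$, and let $b$ be the bound of Lemma \ref{components}. Take $N$ to be a multiple of $c!\,b!$ exceeding all $\chi(W_K/T_K)$ and all primes ramified in $k_0$.

For $p>N$, the $p$-adic cyclotomic character of $k_0$ is onto. Choose $\sigma_0$ acting on $H^2(\bP^1;\Z_p)$ as $\zeta^{-2}$, where $\zeta$ generates $\mu_{p-1}$. Then $\sigma_0^{c!}$ fixes the splitting field of every $\mathbf T_L$. It therefore preserves each variety in the statement and permutes its components, of which there are at most $b$. Take $\sigma=\sigma_0^N$ and $v=\zeta^N$.
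\end{proof}

From now on $p>\max(N,n+1)$, and $\sigma$ and $v$ are fixed. The word {\em rational}, applied to groups, varieties, representations and their maps, means defined over the fixed field of $\sigma$.

\section{Galois symmetry}\label{sec:gal}

Let $\Sm_{\bG}$ be the category of smooth complex $\bG$-varieties, and put $\Sm=\Sm_1$. For $X\in\Sm_{\bG}$ write $\bS[X]=\bS\sm X(\C)_+\in\cS(G)$, and let $X^\sigma$ be the conjugate variety.

\begin{prop}\label{galois}
For each rational reductive group $\bG$ there is an $\bS$-linear symmetric monoidal autoequivalence $\sigma$ of $\cS(G)$, with natural equivalences $\sigma\bS[X]\simeq\bS[X^\sigma]$.

If $\mathbf L\lhd\bH\subseteq\bG$ are rational, then $\Phi^L\mathrm{res}_H:\cS(G)\lra\cS(H/L)$ commutes with $\sigma$, compatibly with these equivalences. For rational varieties with trivial action, the resulting action on cohomology is the \'etale Galois action.
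\end{prop}

\begin{proof}
For $X\in\Sm$, Artin's comparison theorem gives a natural equivalence of commutative $\bS$-algebras
$$\bS^{X(\C)}\simeq\lim_jR\Gamma_{\text{\'et}}(X;\tau_{\leq j}S^0)^{\wedge}_p .$$
The right side depends only on the underlying scheme, which is the same for $X$ and $X^\sigma$. Since $X(\C)$ has the homotopy type of a finite complex, we may dualize. Thus the symmetric monoidal functor $\bS[-]:\Sm\lra\Mod_{\bS}$ is invariant under conjugation. Writing $\cP$ for presheaves of spaces, it follows that $\sigma$ acts on
$$\cB=\cP(\Sm_{\bG})\otimes_{\cP(\Sm)}\Mod_{\bS}$$
as a symmetric monoidal category under $\Mod_{\bS}$.

Let $\cN$ be the category of presheaves of $\bS$-modules on the orbit $\infty$-category of $G$. Taking complex points gives a colimit-preserving symmetric monoidal functor $R:\cB\lra\cN$. We claim it is a localization.

The functor $Y\mapsto Y\times\bG/\bH$ from $\Sm$ to $\Sm_{\bG}$ has right adjoint $X\mapsto X^{\bH}$, and $(Y\times X)^{\bH}=Y\times X^{\bH}$. The induced adjunction on presheaves consists of colimit-preserving $\cP(\Sm)$-linear functors, so it survives base change. Thus $\map_{\cB}(\bG/\bH,-)$ preserves colimits and takes a variety $X$ to $\bS[X^{\bH}]$. Since varieties generate $\cB$, we find
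$$\map_{\cB}(\bG/\bH,B)\simeq\map_{\cN}(G/H,RB)\qquad\text{for all }B.$$
Hence $R$ restricts to an equivalence on the localizing subcategory generated by the orbits. It is therefore the quotient by the right orthogonal of the orbits. Conjugation permutes the orbits, so $\sigma$ descends to $\cN$.

The category $\cS(G)$ is obtained from $\cN$ by universally inverting the representation spheres \cite[Appendix C]{GM}. It suffices to invert $S^U$ for rational representations $U$, since every representation is a summand of one of these. The sphere $S^U$ is the cofibre of $\bS[U\setminus0]\lra\bS[U]$, so it is fixed by $\sigma$. Thus $\sigma$ extends to $\cS(G)$.

Finally, $X\mapsto X^{\mathbf L}$ is a product-preserving functor $\Sm_{\bG}\lra\Sm_{\bH/\mathbf L}$ under $\Sm$ which commutes with conjugation. By the universal properties of the quotient and of the inversion, it induces $\Phi^L\mathrm{res}_H$ together with the stated compatibility.
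\end{proof}

In particular, rational varieties and Thom spaces of rational equivariant vector bundles give $\sigma$-objects. So do inverses of rational representation spheres, and inflations of $\bS$-modules.

\section{The model}\label{sec:model}

\subsection{Standard injectives}
For $1\leq h\leq n$ let $E(h)$ be Johnson--Wilson theory, and put $E(0)=H\Q_p$. At height $0$, smash products of $\bS$-modules are taken over $\bS$. We write $M_h$ for the monochromatic layer and $I_h=(p,\ldots,v_{h-1})$.

\begin{defn}
A {\em coefficient spectrum} of height $h$ is the $K(h)$-localization $F$ of a free $E(h)$-module. It is {\em even} if the generators have even degrees, and {\em sparse} if their degrees are divisible by $2p-2$.
\end{defn}

The modules $\pi_*M_hF$ are the sums of shifts of $E(h)_*/I_h^\infty$. These are precisely the injective $I_h$-power torsion $E(h)_*$-modules, and
$$[Y,F]=[M_hY,M_hF]=\Hom_{E(h)_*}(E(h)_*M_hY,\pi_*M_hF).$$

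Write $\Psi_KX=(\Phi^KX)_{hW_K^e}$, and let $\rho_K$ be the right adjoint of $\Psi_K:\cS(G)\lra\Mod_{\bS}$. If we put $\Theta_{K,h}X=E(h)_*M_h\Psi_KX$, then
\begin{equation}\label{rep}
[X,\rho_KF]=\Hom_{E(h)_*}(\Theta_{K,h}X,\pi_*M_hF).
\end{equation}

\begin{defn}
A {\em standard injective} is a product $\prod_{K,h}\rho_KF_{K,h}$. Here $K$ runs over the conjugacy classes, $0\leq h\leq n$, and $F_{K,h}$ is a coefficient spectrum of height $h$. It is {\em even} or {\em sparse} if all the $F_{K,h}$ are. We let $\cI\subseteq\cS_n(G)$ consist of the retracts of standard injectives.
\end{defn}

By \eqref{rep}, a map is monic exactly when it is injective on all $\Theta_{K,h}$, and every object has a monic map to a standard injective. Geometric fixed points are jointly conservative, so Lemma \ref{local} below shows that the $\Theta_{K,h}$ are too. Thus $\cI$ is an injective class.

\begin{defn}
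The category $\cA_n(G)$ is the abelian category associated to $\cI$.
\end{defn}

We describe it as a category of coalgebras in Subsection \ref{subsec:shape}.

\subsection{Evenness}

\begin{lemma}\label{transfer}
Let $Y$ be the Thom spectrum of a virtual complex $W_L^e$-bundle over an orbit $W_L^e/H$. After conjugation there is a subgroup $A\subseteq H\cap T_L$ such that the map to $Y_{hW_L^e}$ from the corresponding Thom spectrum over $BA$ has a $p$-local section.
\end{lemma}

\begin{proof}
Let $A$ be a maximal $p$-toral subgroup of $H$. Since $\chi(H/A)$ is prime to $p$, the transfer gives a section. Since $\chi(W_L^e/T_L)$ is prime to $p$, the group $A$ has a fixed point on $W_L^e/T_L$, and so is conjugate into $T_L$.
\end{proof}

\begin{lemma}\label{even}
Let $S$ be a subgroup and $V$ a virtual complex representation of $S$.

(i) The groups $K(h)_*\Psi_L(G_+\sm_SS^{-V})$ are even for all $L$ and $h$.

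(ii) If $I$ is an even standard injective, then $\pi_*^S(S^V\sm I)$ and $\pi_*\Phi^KI$ are even and Landweber exact over $BP_*$.
\end{lemma}

\begin{proof}
The spectrum $\Phi^L(G_+\sm_SS^{-V})$ is a complex Thom spectrum over $(G/S)^L$, which is a finite union of $W_L^e$-orbits. Part (i) follows from Lemma \ref{transfer}, because $K(h)_*BA$ is even for abelian $A$.

If $K(h)_*Y$ is even, then $L_{K(h)}(E(h)\sm Y)$ is an even coefficient spectrum \cite[Section 8]{HSt}. Hence $\map(Y,F)$ is a product of even shifts of $F$. By (i), $\pi_*^S(S^V\sm I)$ is therefore a product of even shifts of the modules $\pi_*F_{K,h}$. Landweber exactness passes to products and filtered colimits, and
$$\pi_*\Phi^KI=\colim_{V^K=0}\pi_*^K(S^V\sm I).\qedhere$$
\end{proof}

\begin{defn}
A {\em test object} is the $\bS$-module generated by
$$P=(G_+\sm_{S_K}S^{-V})\sm DB .$$
Here $V$ is a rational representation of $S_K$, and $DB$ is the dual of a finite $p$-local spectrum $B$ with cells in degrees divisible by $2p-2$.
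\end{defn}

\begin{prop}\label{detect}
Let $I$ and $I'$ be even standard injectives. Then $[\Sigma^jI,I']=0$ for odd $j$. For any $j$, a map $\Sigma^jI\lra I'$ is zero if it vanishes on every map from a shift of a test object.
\end{prop}

\begin{proof}
Fix $K$ and $h$, and put $S=S_K$, $T=T_K$ and $Y=\Phi^KI$. We first show that maps from even shifts of test objects to $I$ are jointly surjective on $K(h)_*\Psi_K$.

By Lemma \ref{even} and Landweber's theorem, $K(h)_*Y=Y_*\otimes_{BP_*}BP_*K(h)$. This is even, and is spanned over $K(h)_*$ by the image of $BP_*Y$.

The rational representations $V=U/U^K$ of $S$ suffice to compute $\Phi^K$. A class in $BP_jY$ is therefore represented in $\pi_j^K(S^V\sm B\sm I)$, for such a $V$ and a skeleton $B$ of $BP$. Note that $B\sm I$ is again an even standard injective.

Choose a chain of subgroups from $K$ to $S$ with circles as successive quotients. In the Gysin sequence for each step, the obstruction to extending our class lies in a group of odd degree, which is zero by Lemma \ref{even}. The class therefore extends to $\pi_j^S$, giving a map $\Sigma^jP\lra I$ from a shifted test object.

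The identity coset of $(G/S)^K$ is fixed by $T$. We thus obtain $T$-equivariant maps
$$\Sigma^jDB\lra\Phi^K\Sigma^jP\lra Y,$$
with trivial action on the source, and the given class lies in the image of the composite on $BP$-homology. The sum of these composites is onto on $K(h)_*$.

The homotopy orbit spectral sequences collapse by evenness, so the sum remains onto after taking homotopy $T$-orbits. The map $Y_{hT}\lra Y_{hW_K^e}$ has a section by transfer. This proves the claim.

Now the map $\bigvee\Psi_K\Sigma^jP\lra\Psi_KI$ is onto on $K(h)$-homology, and the $K(h)$-homology of its source is even. Its target and its fibre therefore have even $K(h)$-homology too. For an even coefficient spectrum $F$ of height $h$, it follows that $F^*(\Psi_KI)$ is even and injects in $\prod F^*(\Psi_K\Sigma^jP)$. This is the assertion for $I'=\rho_KF$, and we take products.
\end{proof}

\subsection{One subgroup and one height}
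Let $\cC_{K,h}$ be the category of $K(h)$-local $\bS$-modules with Borel $W_K$-action. Its {\em injectives} are the retracts of objects coinduced from a coefficient spectrum with trivial $W_K^e$-action. Put $d_0=r+n^2+n$.

\begin{lemma}\label{local}
These form an injective class, and every object of $\cC_{K,h}$ has dimension $\leq d_0$.
\end{lemma}

\begin{proof}
Write $W=W_K^e$ and $E=E(h)$. Since $p\nmid|\pi_0W_K|$, each object is a retract of one coinduced from $W$. Coinduction preserves injectives and monic maps, so it suffices to treat $W$-actions. Put $\Theta Y=E_*M_h(Y_{hW})$.

As $p$ does not divide the order of the Weyl group, $E^*BW$ is a power series ring on at most $r$ generators, and the Leray--Hirsch theorem applies to $BT_K\lra BW$. Thus $\Theta Y=0$ implies $K(h)_*(Y_{hT_K})=0$. Gysin sequences then give $Y=0$, so we have an injective class.

The module $\Theta Y$ is a torsion $E_*E$-comodule with a compatible coaction of $C=E_*BW$. Call such an object a $C$-comodule. For a coefficient spectrum, $\Theta F=C\otimes E_*E\otimes\pi_*M_hF$ is cofree and injective, and $[Y,F]=\Hom_C(\Theta Y,\Theta F)$. A resolution of $Y$ thus gives an injective resolution of $\Theta Y$.

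Moreover, if $\Theta Y$ is injective then it is a summand of some $\Theta F$. Realizing the idempotent shows that $Y$ is a retract of $F$. It therefore suffices to bound the injective dimension of $C$-comodules.

For $p>h+1$, the category of $E_*E$-comodules has injective dimension $h^2+h$ \cite{Franke}, \cite[Section 2]{P}. The same bound holds for torsion comodules, whose cofree injectives are injective among all comodules. The functor of $C$-primitives preserves injectives. Its derived functors are Koszul cohomology with respect to the generators of $E^*BW$, so they vanish above degree $r$.

The composite functor spectral sequence now gives $\Ext_C^s(M,-)=0$ for $s>d_0$ whenever $C$ coacts trivially on $M$. Every $M$ has an exhaustive ascending filtration whose subquotients have trivial coaction. By Eklof's lemma the vanishing holds for all $M$.
\end{proof}

\subsection{Injective dimension}
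The functor $\Phi_{K,h}=L_{K(h)}\Phi^K:\cS_n(G)\lra\cC_{K,h}$ has a fully faithful right adjoint $f_{K,h}$, which takes injectives into $\cI$. We give the pair $(K,h)$ the {\em level} $\dim K+n-h$.

\begin{lemma}\label{level}
Let $Y=\prod f_{L,i}Y_{L,i}$, where the product is over pairs of level $\geq\lambda$. Then $\Phi_{K,h}Y=0$ if $(K,h)$ has level $<\lambda$. If $(K,h)$ has level $\lambda$, then $\Phi_{K,h}Y\lra Y_{K,h}$ is an equivalence.
\end{lemma}

\begin{proof}
Suppose $(K,h)$ has level $\leq\lambda$. The product of the factors with $i<h$ is $E(h-1)$-local, and contributes nothing. A factor restricts to zero on $K$ unless $L$ is subconjugate to $K$. This leaves the factors with $i=h$ and $L$ conjugate to a subgroup of finite index in $K$. There are finitely many, and none if the level is less than $\lambda$. We must show that those with $L\neq K$ contribute nothing.

The restriction of such a factor to $K$ is a finite product of objects of the same kind, formed in $K$, one for each $K$-conjugacy class of $G$-conjugates $L'\subset K$ of $L$. (This is adjoint to the usual formula for the geometric fixed points of an induced spectrum.) The term for $L'$ is coinduced from $N_K(L')$, so $\Phi^K$ kills it unless $L'$ is normal.

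If $L'$ is normal, then $\Phi^K$ of this term is a module over the Tate spectrum $(L_hS^0)^{t(K/L')}$. This Tate spectrum is $K(h)$-acyclic by the theorem of Hovey and Sadofsky \cite{HSa}.
\end{proof}

\begin{prop}\label{dimension}
The injective dimension of $\cA_n(G)$ is at most $d=(\dim G+n+1)(d_0+1)$.
\end{prop}

\begin{proof}
Suppose $\Phi_{K,h}X=0$ at all levels below $\lambda$. At levels $\geq\lambda$, choose monic maps $\Phi_{K,h}X\lra J_{K,h}$ to injectives. Their adjoint $X\lra\prod f_{K,h}J_{K,h}$ is monic. By Lemma \ref{level}, its cofibre still vanishes below level $\lambda$, and at level $\lambda$ it gives the cofibres of the chosen maps.

After $d_0$ repetitions the objects at level $\lambda$ are injective, by Lemma \ref{local}. At the next step we choose identity maps at that level, and the cofibre vanishes there too. There are $\dim G+n+1$ levels, so every $\piA X$ has injective dimension $\leq d$.

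By Proposition \ref{detect} there are no non-zero maps between even standard injectives and their odd shifts. Thus $\cA_n(G)$ is the product of an even part and an odd part. An even object $M$ is the kernel of $\piA I\lra\piA I'$ for a map of even standard injectives. If $X$ is the fibre of this map, then $M$ is the even part of $\piA X$. The bound therefore holds for $M$, and by shifting it holds for all objects.
\end{proof}

\section{Purity}\label{sec:pure}

For a rational group $W$, let $F_W=F(EW_+,F)$ represent Borel $F$-cohomology. It is the $W_+$-localization of the inflation of $F$. Since $\sigma$ fixes $W_+$, the object $F_W$ is canonically a $\sigma$-object. The universal property of localization makes this structure compatible with restriction to rational subgroups and with module pairings.

Now $\rho_LF$ is the value on $F_{W_L^e}$ of the right adjoint to $\Phi^L:\cS(G)\lra\cS(W_L^e)$. By Proposition \ref{galois}, standard injectives are thus $\sigma$-objects. For any $\sigma$-object $X$, the isomorphism
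\begin{equation}\label{borel}
[\Sigma^jX,\rho_LF]\cong F_{W_L^e}^{-j}(\Phi^LX)
\end{equation}
commutes with $\sigma$.

Test objects are also $\sigma$-objects. Indeed, choose a rational representation $U$ of $G$ restricting to $V\oplus V^\perp$ on $S_K$. Then
$$G_+\sm_{S_K}S^{-V}\simeq S^{-U}\sm\mathrm{Th}(\bG\times_{\mathbf S_K}V^\perp).$$

\begin{defn}
A $\sigma$-object $Y$ of $\cS(W)$ is {\em pure} if $\sigma$ acts on $F_W^{-j}(Y)$ as $v^j$, for all $j$ and all sparse coefficient spectra $F$.
\end{defn}

\subsection{Abelian groups}

\begin{lemma}\label{abelian}
Let $A$ be a subgroup of a split rational torus $T$, and let $V$ be a virtual rational representation of $A$. Then $S^V$ is pure in $\cS(A)$.
\end{lemma}

\begin{proof}
Put $u=v^{-2}$ and $s=\dim T$. The rational $T$-varieties $(\mathbb A^{a+1}\setminus0)^s$ approximate $ET$. Their projections to $(\bP^a)^s$ identify the action of $\sigma$ on
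$$F_T^*=F^*[[x_1,\ldots,x_s]]$$
with the Galois action on $\lim_aF^*((\bP^a)^s)$.

On the $p$-completion $K(\Z_p,2)$ of $\bP^\infty$, the Galois automorphism is multiplication by $u$, as in \cite{Sul}. Hence $\sigma x_i=[u](x_i)$. Since the formal group law is $p$-typical and $u\in\mu_{p-1}$, we have $[u](x_i)=ux_i$.

By sparseness, a class of degree $2i$ involves only monomials whose total exponent is congruent to $i$ modulo $p-1$. It is therefore multiplied by $u^i=v^{-2i}$. Thus $S^0$ is pure for $T$. It is also pure for $A$, since $F_T^*\lra F_A^*$ is onto.

Next let $\alpha$ be a character of $T$, and let $t_\alpha$ be its Thom class in Borel $L_{K(h)}E(h)$-cohomology. We claim that $\sigma t_\alpha=ut_\alpha$. If $\alpha$ is non-trivial, this holds because restriction along $S^0\lra S^\alpha$ is injective. If $\alpha$ is trivial, it is the action on $H^2(\bP^1)$.

The Thom isomorphism now shows that $Y$ is pure if and only if $Y\sm S^\alpha$ is. Every character of $A$ extends to $T$, so the lemma follows.
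\end{proof}

\subsection{Maps between injectives}

\begin{lemma}\label{testpure}
If $P$ is a test object and $I$ is a sparse standard injective, then $\sigma$ acts on $[\Sigma^jP,I]$ as $v^j$.
\end{lemma}

\begin{proof}
The factor $DB$ can be absorbed in the coefficients, since $B\sm F$ is again sparse. Put $W=W_L^e$. By \eqref{borel}, it suffices to prove the purity of
$$Y=\Phi^L(G_+\sm_{S_K}S^{-V})=S^{-U^L}\sm\mathrm{Th}(\xi)$$
in $\cS(W)$. Here $\xi$ is a rational equivariant vector bundle over $Z=(\bG/\mathbf S_K)^{\mathbf L}$.

By Lemma \ref{transfer}, the restriction maps
$$F_W^*(Y)\lra F_A^*(S^{\xi_z-U^L}),\qquad A\subseteq T_L,\quad z\in Z^{\mathbf A},$$
are jointly injective. The representation $\xi_z$ is a sum of characters, so there is an isomorphism $\iota:V'\lra\xi_z$ from a rational representation of $\mathbf A$. By Lemma \ref{abelian}, it remains to show that the map $S^{V'}\lra\mathrm{Th}(\xi)$ induced by $\iota$ is fixed by $\sigma$ up to $A$-homotopy.

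By naturality in Proposition \ref{galois}, its conjugate is induced by $\iota^\sigma:V'\lra\xi_{\sigma z}$. The points $z$ and $\sigma z$ lie in the same component of $Z^{\mathbf A}$, by Proposition \ref{sigma}. The group of $A$-automorphisms of $V'$ is connected. Hence $\iota$ and $\iota^\sigma$ are joined by a path of equivariant isomorphisms from $V'$ to fibres of $\xi$, which gives the required homotopy.
\end{proof}

\begin{prop}\label{purity}
If $I$ and $I'$ are sparse standard injectives, then $\sigma$ acts on $[\Sigma^jI,I']$ as $v^j$.
\end{prop}

\begin{proof}
Let $f:I\lra I'$ have degree $j$, and let $g:P\lra I$ be a map of degree $i$ from a test object. Applying Lemma \ref{testpure} to $g$ and to $fg$ gives
$$v^i\,\sigma(f)\circ g=\sigma(f\circ g)=v^{i+j}f\circ g .$$
Thus $\sigma(f)-v^jf$ vanishes on every such $g$, and it is zero by Proposition \ref{detect}.
\end{proof}

\section{Applications to models for equivariant spectra}\label{sec:app}

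\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N$, $\sigma$ and $v$ from Proposition \ref{sigma}. The autoequivalence of Proposition \ref{galois} is $\bS$-linear. It therefore preserves $\cS_n(G)$, which is the category of modules over the idempotent algebra $L_n\bS$.

We apply Theorem \ref{criterion}, taking $\cI_0$ to be the sparse standard injectives. The injective dimension is at most $d$ by Proposition \ref{dimension}. Condition (i) follows by sorting the generators of the coefficient spectra according to their degree modulo $2p-2$. Condition (ii) is Proposition \ref{purity}. The order of $v$ satisfies
$$m\geq(p-1)/N\geq d+k+1,$$
so we obtain the equivalence of homotopy $k$-categories.

Finally, the triangulation of the homotopy category of a stable $\infty$-category is determined by its homotopy $3$-category \cite[Appendix]{PP}.
\end{proof}

\begin{remark}
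Some restriction on $k$ is unavoidable. The object of $\cS_n(G)$ concentrated over $G$ with geometric fixed points $L_n\bS$ has endomorphism spectrum $L_n\bS$. For $n\geq1$ this is not an $H\Z$-module, whereas all mapping spectra in $D(\cA_n(G))$ are.
\end{remark}

\subsection{The shape of the model}\label{subsec:shape}
Extend the functors $\Theta_{K,h}$ from injectives to $\cA_n(G)$ by left exactness. They give a functor
$$\Theta:\cA_n(G)\lra\prod_{K,h}\{I_h\text{-power torsion }E(h)_*\text{-modules}\},$$
with $\Theta\,\piA X=(\Theta_{K,h}X)_{K,h}$. By \eqref{rep}, maps from $M$ to a standard injective are maps from $\Theta M$ to the corresponding family of injective torsion modules. Thus $\Theta$ is exact and faithful, and has a right adjoint. By Beck's theorem, $\cA_n(G)$ is the category of coalgebras for a left exact comonad on families of torsion modules.

The values of this comonad are governed by the formula underlying Lemma \ref{even}:
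$$\pi_*\Phi^K\Big(\prod_L\rho_LF_L\Big)=\colim_{V^K=0}\ \prod_L\ \prod_z\ F_L^{-*}\big((BH_z)^{-V_z}\big).$$
Here $z$ runs through the $W_L^e$-orbits of $(G/K)^L$, the group $H_z$ is the isotropy group, and $V_z$ is the $L$-fixed part of the fibre of $G\times_KV$. After Thom isomorphisms, the maps in the colimit multiply by Euler classes. This is the pattern $\mathcal E_K^{-1}\prod_L$ of \cite{G3}, with ordinary cohomology replaced by the $F_L$.

\subsection{Prescribed heights}

\begin{cor}\label{support}
Assume the hypotheses of Theorem \ref{main}, and let $\Lambda$ be any set of pairs $(K,h)$. The following have equivalent homotopy $k$-categories:
\begin{itemize}
\item the objects $X$ of $\cS_n(G)$ with $K(h)_*\Phi^KX=0$ for all $(K,h)\notin\Lambda$;
\item the objects $M$ of $D(\cA_n(G))$ with $\Theta_{K,h}H_*M=0$ for all $(K,h)\notin\Lambda$.
\end{itemize}
In particular this gives algebraic models for $p$-complete $E(n)$-local $G$-spectra and for $K(n)$-local $G$-spectra.
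\end{cor}

\begin{proof}
The equivalence is compatible with homology. By Lemma \ref{local}, $\Theta_{K,h}X$ vanishes exactly when $K(h)_*\Phi^KX$ does.

Taking $\Lambda=\{h\geq1\}$ gives the $p$-torsion $E(n)$-local $G$-spectra, which are $\bS$-modules in a unique way. Completion is an equivalence from these to the $p$-complete ones. Taking $\Lambda=\{h=n\}$ gives the monochromatic $G$-spectra, which are equivalent in the same way to those local for the inflation of $K(n)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGPW} S.~Balchin, J.P.C.~Greenlees, L.~Pol and J.~Williamson, {\em Torsion models for tensor-triangulated categories}, arXiv:2501.05180.
\bibitem{BGK} D.~Barnes, J.P.C.~Greenlees and M.~K\k{e}dziorek, {\em An algebraic model for rational toral $G$-spectra}, Algebr. Geom. Topol. 19 (2019).
\bibitem{BSS} T.~Barthel, T.~Schlank and N.~Stapleton, {\em Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. 220 (2020).
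\bibitem{Bous} A.K.~Bousfield, {\em On the homotopy theory of $K$-local spectra at an odd prime}, Amer. J. Math. 107 (1985).
\bibitem{CH} J.~Cirici and G.~Horel, {\em \'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022).
\bibitem{tD} T.~tom Dieck, {\em A finiteness theorem for the Burnside ring of a compact Lie group}, Compositio Math. 35 (1977).
\bibitem{Franke} J.~Franke, {\em Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint (1996).
\bibitem{Freyd} P.~Freyd, {\em Representations in abelian categories}, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.
\bibitem{GM} D.~Gepner and L.~Meier, {\em On equivariant topological modular forms}, Compositio Math. 159 (2023).
\bibitem{G3} J.P.C.~Greenlees, {\em Rational torus-equivariant stable homotopy III: comparison of models}, J. Pure Appl. Algebra 220 (2016).
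\bibitem{Gspec} J.P.C.~Greenlees, {\em The spectral space of conjugacy classes of subgroups of a compact Lie group}, arXiv:2509.19409.
\bibitem{GSp2} J.P.C.~Greenlees, {\em Rational $Sp(2)$-equivariant cohomology theories I: dominant subgroups}, arXiv:2604.25005.
\bibitem{GS} J.P.C.~Greenlees and B.~Shipley, {\em An algebraic model for rational torus-equivariant spectra}, J. Topol. 11 (2018).
\bibitem{HSa} M.~Hovey and H.~Sadofsky, {\em Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).
\bibitem{HSt} M.~Hovey and N.P.~Strickland, {\em Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.
\bibitem{Milnor} J.~Milnor, {\em On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem{PP} I.~Patchkoria and P.~Pstr\k{a}gowski, {\em Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.
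\bibitem{P} P.~Pstr\k{a}gowski, {\em Chromatic homotopy theory is algebraic when $p>n^2+n+1$}, Adv. Math. 391 (2021).
\bibitem{Sul} D.~Sullivan, {\em Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).
\end{thebibliography}
\end{document}
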